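\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{question}{Question}

\newcommand{\tw}{\mathrm{tw}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\ball}{\mathbf{B}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Texp}{\mathsf{Texp}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cH}{\mathcal{H}}

\title{Optimal Strong-Diameter Padded Decomposition\\ For Minor-Free Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A strong $(\beta,\delta,\Delta)$-padded decomposition of a weighted graph is a random partition in which every cluster induces a subgraph of diameter at most $\Delta$, and every ball of radius $\gamma\Delta$, for $\gamma\le\delta$, stays in one cluster with probability at least $e^{-\beta\gamma}$. In the weak version, diameters are measured in the whole graph. There the optimal padding parameter $\beta$ is known: it is $\Theta(\log\tw)$ for graphs of treewidth $\tw$ (Filtser et al.) and $\Theta(\log r)$ for $K_r$-minor-free graphs (Conroy and Filtser). For strong diameter, the best bounds independent of the size of the graph were $O(\tw)$ and $O(r)$.

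We close this exponential gap: every $K_r$-minor-free graph admits a strong padded decomposition with $\beta=O(\log r)$ and $\delta=\Omega(1)$. We also construct strong sparse covers for these graphs with constant padding and sparsity $\poly(r)$. These results answer two questions of Conroy and Filtser.
\end{abstract}

\section{Introduction}\label{sec:intro}

Many graph algorithms begin by breaking the input into clusters of small diameter, at random, so that nearby vertices tend to stay together. The diameter of a cluster $C$ in a weighted graph $G=(V,E,w)$ can be measured in two ways. Its \emph{weak} diameter uses distances in $G$, and its \emph{strong} diameter uses distances in the induced subgraph $G[C]$. A cluster of small weak diameter need not even be connected. Applications that route inside a cluster, or replace it by a spanning tree, need the strong notion.

A random partition $\mathcal P$ of $V$ is a strong (respectively, weak) \emph{$(\beta,\delta,\Delta)$-padded decomposition} if its clusters always have strong (weak) diameter at most $\Delta$, and
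\[
\Pr[\ball_G(v,\gamma\Delta)\text{ lies in one cluster of }\mathcal P]\ \ge\ e^{-\beta\gamma}
\qquad\text{for all } v\in V \text{ and } \gamma\in[0,\delta].
\]
If one exists for every $\Delta>0$, then $G$ admits a \emph{$(\beta,\delta)$-padded decomposition scheme}. We call $\beta$ the padding parameter.

For weak diameter, Klein, Plotkin and Rao~\cite{KPR93} obtained $\beta=O(r^3)$ in $K_r$-minor-free graphs. This was lowered to $O(r^2)$ in~\cite{FT03} and to $O(r)$ in~\cite{AGGNT19}. Filtser et al.~\cite{FFIKLMZ25} proved the bound $O(\log\tw)$ for graphs of treewidth $\tw$, and Conroy and Filtser~\cite{CF25} then proved $O(\log r)$ for all $K_r$-minor-free graphs. Expanders show that both bounds are tight~\cite{Bar96}.

Much less is known for strong diameter. Logarithmic bounds hold in terms of the number of vertices~\cite{Bar96}, the pathwidth, and the genus~\cite{AGGNT19}. For $K_r$-minor-free graphs, the first bound was exponential in $r$~\cite{AGMW10}. It was followed by $O(r^2)$~\cite{AGGNT19} and by Filtser's strong $(O(r),\Omega(1/r))$-padded decomposition scheme~\cite{Fil19}. Conroy and Filtser~\cite{CF25} point out that nothing better is known even in terms of treewidth, and leave the following problem open.

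\begin{question}
Do $K_r$-minor-free graphs, or at least graphs of treewidth $r$, admit strong padded decompositions with padding parameter $O(\log r)$?
\end{question}

Our main result is a positive answer.

\begin{theorem}\label{thm:main}
Every weighted $K_r$-minor-free graph admits a strong $(O(\log r),\Omega(1))$-padded decomposition scheme. In particular, every weighted graph of treewidth $\tw\ge2$ admits a strong $(O(\log\tw),\Omega(1))$-padded decomposition scheme. The partitions can be sampled efficiently.
\end{theorem}

Both parameters are optimal up to absolute constants, which we do not try to optimize. The proof for treewidth is self-contained. For minor-free graphs we use one deep external result, the graph minor structure theorem with the polynomial bounds of Gorsky, Seweryn and Wiederrecht~\cite{GSW25}.

\paragraph*{Sparse Covers.}
A strong \emph{$(\beta,s,\Delta)$-sparse cover} is a family of clusters of strong diameter at most $\Delta$ such that every ball of radius $\Delta/\beta$ lies in some cluster and no vertex lies in more than $s$ clusters. A \emph{scheme} again provides one for every $\Delta$. Constant $\beta$ together with polynomial sparsity was known only for weak diameter~\cite{FFIKLMZ25,CF25}. For strong diameter and sparsity independent of the size of the graph, the known pairs $(\beta,s)$ for $K_r$-minor-free graphs were $(O(r),O(r^2))$ and $(4+\varepsilon,O(1/\varepsilon)^r)$~\cite{Fil24}. Removing this exponential dependence is a second open problem of~\cite{CF25}.

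\begin{theorem}\label{thm:cover}
Every weighted $K_r$-minor-free graph admits a strong $(O(1),\poly(r))$-sparse cover scheme.
\end{theorem}

\paragraph*{Piece Forests.}
The clusters of~\cite{FFIKLMZ25} are weak because the paths to their centers run through older clusters. Decomposing each cluster again pays the padding parameter again, and may have to be repeated many times. We arrange that each vertex takes part in the next repetition with probability at most $1/2$, so that the costs form a geometric series. The vertices that do not take part are attached afterwards to the clusters returned by the recursion. Attaching them is cheap provided that only a few clusters compete for them, and the following structure guarantees this.

For $X\subseteq Y\subseteq V$, say that $X$ \emph{$R$-dominates} $Y$ if every vertex of $Y$ is within distance $R$ of $X$ in $G[Y]$.

\begin{definition}[Piece Forest]\label{def:forest}
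A \emph{$\Delta$-piece forest} of $G$ is a partition of $V$ into \emph{pieces}, arranged in a rooted forest. Each piece $A$ has a family of \emph{ports}, which are pairs $(P,T)$ with $\emptyset\ne T\subseteq P\subseteq A$. We require:
\begin{itemize}
\item \textsc{Separation.} For each port $(P,T)$ of $A$, the set $P\setminus T$ has no neighbor in $A\setminus P$, and is disjoint from $P'$ for every other port $(P',T')$ of $A$.
\item \textsc{Domination.} For each port, $T$ $7\Delta$-dominates $P$. Each non-root piece $A'$ is assigned to a port $(P,T)$ of its parent, and $P$ $13\Delta$-dominates $P\cup A'$.
\end{itemize}
\end{definition}

We will recurse on every second level of the forest. The clusters that meet $T$ then take over the rest of the port and the pieces assigned to it.

\paragraph*{Frames.}
Consider a rooted tree decomposition with bags $W_t$. The \emph{adhesion set} $S_t$ is the intersection of $W_t$ with the bag of the parent of $t$; it is empty at the root. The vertices of $X_t=W_t\setminus S_t$ are \emph{introduced} at $t$, and $V_t$ is the set of vertices introduced at $t$ or below it. For treewidth it suffices to consider small adhesion sets. To handle surfaces and vortices we also allow them to contain shortest paths.

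In a rooted forest $F$, the \emph{$F$-path} of a vertex $x$ is the path from $x$ to the root of its tree. We call this root the \emph{base} of $x$.

\begin{definition}[Frame]
For $k\ge1$, a \emph{$k$-frame} of $G$ consists of a rooted tree decomposition, a rooted forest $F\subseteq G$ on the vertex set $V$, and a function $h:V\to\mathbb R$, such that:
\begin{itemize}
\item $|h(x)-h(y)|\le w(x,y)$ for every edge $xy$, and $h(y)=h(x)+w(x,y)$ if $y$ is a child of $x$ in $F$;
\item every adhesion set is the vertex set of a union of at most $k$ $F$-paths.
\end{itemize}
\end{definition}

A tree decomposition with $|S_t|\le k$ for all $t$ is a $k$-frame, with $F$ edgeless and $h=0$. Call $B\subseteq V$ a \emph{$\rho$-set} if it has strong diameter at most $\rho$. Our main lemma, proved in Section~\ref{sec:construction}, is the following.

\begin{lemma}\label{lem:main}
There is an absolute constant $c$ such that, given a $k$-frame of $G$ and $\Delta>0$, one can efficiently sample a $\Delta$-piece forest with the following properties.
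\begin{enumerate}
\item[(i)] For every root piece $A$ there is a node $t$ such that $A\subseteq V_t$ and $A\cap X_t$ $13\Delta$-dominates $A$. If $t$ is a leaf, then $A$ has no ports.
\item[(ii)] Every $\rho$-set with $\rho\le\Delta/6$ lies in one piece with probability at least $(k+2)^{-c\rho/\Delta}$.
\item[(iii)] For every port $(P,T)$, the forest $F[T]$ has total weight at most $k\Delta$. For a vertex $v$, consider the at most two ports $(P,T)$ such that $v\in P\setminus T$ or the piece of $v$ is assigned to $(P,T)$. Let $\kappa(v)$ be the total number of components of their forests $F[T]$. Then $\E[\kappa(v)]\le(k+2)^c$.
\end{enumerate}
\end{lemma}

\paragraph*{Related Techniques.}
The zones of Section~\ref{sec:zones} are a randomized, top-down variant of the cores of~\cite{FFIKLMZ25}, and Lemma~\ref{lem:packing} plays the role of the packing property of their tree-ordered nets. The zones are grown with the cone distances of Elkin, Emek, Spielman and Teng~\cite{EEST08}. Clustering by exponential shifts is due to Miller, Peng and Xu~\cite{MPX13}; we use truncated shifts as in~\cite{Fil19}. Our treatment of surfaces and vortices follows the standard arguments for local and layered treewidth~\cite{Epp00,Gro03,DMW17}. The new ingredients are the piece forest and the recursion on half of its levels.

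\section{Preliminaries}\label{sec:prelim}

\paragraph*{Graphs.}
Graphs are finite and undirected, and need not be connected. We assume that all weights are positive, since edges of weight zero can be contracted first. A set has \emph{radius} at most $R$ if one of its vertices $R$-dominates it. Its strong diameter is then at most $2R$. A ball of radius $\rho$ is a $2\rho$-set, and the two ends of an edge $e$ form a $w(e)$-set. A partition \emph{cuts} a set if no cluster contains it.

\paragraph*{Tree Decompositions.}
Every node counts as its own ancestor and descendant. Put $U_t=V_t\cup S_t$. All neighbors of $V_t$ lie in $U_t$. If $t$ is a proper descendant of $s$, then $W_s\cap V_t=\emptyset$. Hence:
\begin{equation}\label{eq:cross}
\text{on any path from $W_s$ to $U_t$, the last vertex outside $V_t$ lies in $S_t$.}
\end{equation}
If neither of $t,t'$ is an ancestor of the other, then $V_t\cap U_{t'}=\emptyset$. For a connected set $B$, let $t_B$ be the highest node whose bag meets $B$. Then $B\subseteq V_t$ exactly when $t$ is an ancestor of $t_B$.

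\subsection{Exponential Shifts}

Fix $\Delta$. Let $\Texp(\lambda)$ be the distribution on $[0,\Delta]$ with density proportional to $e^{-\lambda x}$, and put $\eta=1/(e^{\lambda\Delta}-1)$.

\begin{lemma}\label{lem:shift}
Let $\xi\sim\Texp(\lambda)$ be independent of all other random choices, and let $b\ge0$. Suppose that, with the other choices fixed, whenever an event $\mathcal E$ holds at $\xi=a$, the event $\mathcal E'$ holds for all $\xi\in(a+b,\Delta]$. Then $\Pr[\mathcal E]+\eta\le e^{\lambda b}(\Pr[\mathcal E']+\eta)$.
\end{lemma}
\begin{proof}
For $a\ge0$ we have $\Pr[\xi\ge a]+\eta=e^{-\lambda\min\{a,\Delta\}}/(1-e^{-\lambda\Delta})$. Fix the other choices, and apply this identity at $a$ and $a+b$, where $a$ is the infimum of the values at which $\mathcal E$ holds. If there are no such values, the inequality is trivial.
\end{proof}

Summing Lemma~\ref{lem:shift} over at most $K$ events (in expectation) will give inequalities of the form
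\begin{equation}\label{eq:sum}
1+K\eta\le e^{\lambda b}(p+K\eta),
\end{equation}
where $p$ is a probability of success. Suppose that $e^{\lambda\Delta/2}\ge2K\ge2$. Then $K\eta\le e^{-\lambda\Delta/2}$. Writing \eqref{eq:sum} as $1-p\le(1-e^{-\lambda b})(1+K\eta)$, we obtain
\begin{equation}\label{eq:conseq}
1-p\le2\lambda b,\qquad\text{and}\qquad p\ge e^{-2\lambda b}\ \text{ if } b\le\Delta/2 .
\end{equation}

Let $Y\subseteq V$, and let $\Sigma_1,\dots,\Sigma_m$ be disjoint vertex sets, called \emph{sources}, each contained in $Y$ or disjoint from $Y$. Let $f_i(v)$ be the distance from $\Sigma_i$ to $v$ in $G[Y\cup\Sigma_i]$. The sources have \emph{reach} $R$ if $\min_if_i(v)\le R$ for all $v\in Y$. The \emph{shifted Voronoi partition} draws independent shifts $\xi_i\sim\Texp(\lambda)$ and puts each $v\in Y$ in the \emph{cell} $A_i$ that minimizes $f_i(v)-\xi_i$, breaking ties by index. It has two standard properties.
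\begin{enumerate}
\item[(V1)] Every $v\in A_i$ has a \emph{route}: a path of length at most $R+\Delta$ from $v$ to $\Sigma_i$ that lies in $A_i$, except for its last vertex when $\Sigma_i\cap Y=\emptyset$.
\item[(V2)] The cell $A_i$ grows with $\xi_i$. If it meets a $\rho$-set $B\subseteq Y$, then raising $\xi_i$ by more than $2\rho$ makes it contain $B$.
\end{enumerate}
For (V1), follow a shortest path from $v$ to $\Sigma_i$. Along its part in $Y$, the function $f_i$ drops at least as fast as any $f_j$. For (V2), note that each $f_j$ varies by at most $\rho$ on $B$, or is infinite on all of $B$.

\begin{lemma}[Extension]\label{lem:extend}
Let $m$ sources, all disjoint from $Y$, have reach $R$. One can partition $Y$ at random into sets $A_i$ such that $\Sigma_i$ $(R+\Delta)$-dominates $\Sigma_i\cup A_i$, and every $\rho$-set $B\subseteq Y$ with $\rho\le\Delta/4$ is uncut with probability at least $(2m)^{-8\rho/\Delta}$.
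\end{lemma}
\begin{proof}
Take the shifted Voronoi partition with $\lambda=2\ln(2m)/\Delta$. By (V2), Lemma~\ref{lem:shift} applies to the events ``$A_i$ meets $B$'' and ``$A_i\supseteq B$'' with $b=2\rho$. Summing over $i$ gives \eqref{eq:sum} with $K=m$. Now use \eqref{eq:conseq} and (V1).
\end{proof}

\subsection{From Minor-Free Graphs to Frames}

The \emph{torso} of a node $t$ is $G[W_t]$ with $W_t\cap W_{t'}$ made into a clique for each neighbor $t'$ of $t$. A graph $\Gamma$ is \emph{$\tau$-almost embeddable} if it is the union of a graph $\Gamma_0$, embedded in a surface of Euler genus at most $\tau$, and at most $\tau$ disjoint graphs, called \emph{vortices}, of the following kind. Each vortex has its own disc, and the interiors of these discs avoid $\Gamma_0$ and each other. The vertices that a vortex shares with $\Gamma_0$ are its \emph{boundary vertices} $x_1,\dots,x_m$, which lie in this order around its disc. The vortex has a path decomposition $(B_1,\dots,B_m)$ with $x_j\in B_j$ and $|B_j|\le\tau$.

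\begin{theorem}[\cite{RS03,GSW25}]\label{thm:gmst}
There is $\tau=r^{O(1)}$ such that every $K_r$-minor-free graph has a tree decomposition whose adhesion sets have size at most $\tau$, and in which every torso becomes $\tau$-almost embeddable after deleting at most $\tau$ vertices, called apices. A randomized algorithm finds this structure, with high probability, in time polynomial in $r$ and the size of the graph.
\end{theorem}

The next lemma is the usual tree--cotree argument~\cite{Epp00,DMW17}. We include the proof because we need it for an arbitrary spanning tree.

\begin{lemma}\label{lem:cotree}
A connected graph of Euler genus $g$ with a rooted spanning tree $J$ has a tree decomposition in which every bag is a union of at most $2g+3$ $J$-paths.
\end{lemma}
\begin{proof}
We may assume there are at least three vertices. Triangulate a cellular embedding of Euler genus $g$, allowing loops and parallel edges. The duals of the edges outside $J$ form a connected graph on the faces. Choose a spanning tree $J'$ of it. By Euler's formula, $g$ edges are left over. The bag of a face consists of the $J$-paths of its corners and of the ends of the leftover edges. Every edge lies in a bag.

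Suppose that $u$ is not in every bag. Then no leftover edge touches the subtree of $J$ below $u$, and $u$ is in the bag of a face exactly when the face has a corner in that subtree. Walk around the subtree, from one side of the edge above $u$ to the other. This visits all such faces and crosses only edges dual to $J'$. So these faces are connected in $J'$.
\end{proof}

\begin{lemma}\label{lem:frames}
There is $k=r^{O(1)}$ such that every $K_r$-minor-free graph $G$ has a rooted tree decomposition with all $|S_t|\le k$ and the following property. Let $|X_t|>1$, and let $A\subseteq V_t$ be a connected set meeting $X_t$. Call the components of $G[A\setminus X_t]$ \emph{lobes}. Then:
\begin{enumerate}
\item[(a)] every lobe has at most $k$ neighbors in $A$;
\item[(b)] $G[A]$ has a $k$-frame in which every node that introduces more than one vertex is a leaf and introduces only vertices of a single lobe.
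\end{enumerate}
\end{lemma}

For graphs of treewidth $\tw$ the lemma is immediate with $k=\tw+1$, by introducing the vertices one at a time.

\begin{proof}
Root the decomposition of Theorem~\ref{thm:gmst}. Above each node, insert a path of new nodes that introduce, one at a time, those of its apices that are not in its adhesion set. Adhesion sets now have size at most $2\tau$. A node $t$ with $|X_t|>1$ is an original node, and $X=A\cap X_t$ is contained in the $\tau$-almost embeddable part $\Gamma$ of its torso. A lobe $L$ lies in $V_{t'}$ for a child $t'$ of $t$. So its set $N(L)$ of neighbors in $A$ lies in $X\cap S_{t'}$, and is a clique of $\Gamma$. This proves (a).

Let $X^0$ consist of all vertices of $X$ that lie in vortices, together with one arbitrary vertex of $X$. Put $h(v)=d_{G[A]}(X^0,v)$. Take a shortest-path forest of $G[A]$ rooted at $X^0$. Let $F$ be the union of its paths from $X$ to $X^0$, with all other vertices of $A$ added as isolated roots. Define a forest $F^*$ on $X$ by joining each $x\in X\setminus X^0$ to the next vertex of $X$ on its $F$-path. These two vertices are adjacent in $G$ or are neighbors of a common lobe, so they are adjacent in $\Gamma$. Since $x$ is in no vortex, the edge belongs to $\Gamma_0$.

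Add to $\Gamma_0$ the path $x_1\cdots x_m$ in each disc. Add also a new vertex $\omega$, adjacent to all boundary vertices and to $X^0\cap V(\Gamma_0)$. This needs at most $\tau$ handles, so the Euler genus is at most $3\tau$. The component of $\omega$ contains $X\cap V(\Gamma_0)$. The edges at $\omega$ and the edges of $F^*$ contain no cycle, so they extend to a spanning tree $J$ of this component, which we root at $\omega$. Every $J$-path contains at most one boundary vertex, and its intersection with $X$ is empty or an $F^*$-path.

Apply Lemma~\ref{lem:cotree}, add the vortex bag $B_j$ to every bag containing $x_j$, and restrict all bags to $X$. As consecutive boundary vertices are adjacent, this gives a tree decomposition of $\Gamma[X]$. Each bag is a union of at most $k=(6\tau+3)(\tau+1)$ $F^*$-paths.

Now replace each of these $F^*$-paths by the corresponding $F$-path. A vertex $u$ of a lobe $L$ enters exactly those bags that contain some $x\in N(L)$ whose $F$-path passes through $u$. Since $N(L)$ is a clique, these bags, if there are any, form a subtree that includes every bag containing $N(L)$. For each lobe $L$, choose a bag $W\supseteq N(L)$ and attach to it a leaf with bag $W\cup L$. The result is a tree decomposition of $G[A]$. Root it at a node other than these leaves.

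Finally, subdivide the tree (and extend it above the root) so that all nodes other than these leaves introduce their vertices one at a time, in order of increasing $h$. Every adhesion set contains the $F$-path of each of its vertices and is covered by $k$ $F$-paths. It is therefore a union of at most $k$ $F$-paths.
\end{proof}

\section{Strong Padded Decomposition}\label{sec:padded}

In this section we derive Theorem~\ref{thm:main} from Lemma~\ref{lem:main}. With $\Delta$ fixed, say that a random partition has \emph{rate} $\alpha$ if every $\rho$-set with $\rho\le\Delta/80$ is uncut with probability at least $e^{-\alpha\rho}$.

\subsection{Gluing Along a Piece Forest}

The next lemma combines partitions of the pieces into a partition of $G$. The partitions of non-root pieces are allowed to be worse by a factor of $1/\ln2>1.44$, while the lemma loses only a factor of $1.1$. This gain drives the recursion.

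\begin{lemma}\label{lem:glue}
Let $G$ have a $k$-frame, let $\alpha\ge80/\Delta$, and sample a $\Delta$-piece forest by Lemma~\ref{lem:main}. Suppose that, given the forest, each piece $A$ has a random partition $\cQ_A$ into connected clusters such that:
\begin{itemize}
\item if $A$ is a root, then $\cQ_A$ has rate $\alpha$;
\item otherwise, for every $\rho$, $\cQ_A$ cuts each $\rho$-set in $A$ with probability at most $\alpha\rho/\ln2$.
\end{itemize}
Then $G$ has a random partition of rate $1.1\alpha+O(\log(k+\alpha\Delta))/\Delta$. Each of its clusters is $21\Delta$-dominated by a cluster of some $\cQ_A$, and equals that cluster if $A$ has no ports.
\end{lemma}
\begin{proof}
Choose a parity uniformly at random. A non-root piece is \emph{passive} if its depth has this parity. All other pieces are \emph{active}. The parent of a passive piece is active. Sample $\cQ_A$ for the active pieces only.

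Consider a port $(P,T)$ of an active piece $A$. Its sources are the clusters of $\cQ_A$ that meet $T$. By connectivity and \textsc{Separation}, every other cluster that meets $P$ lies in $P\setminus T$. Dissolve these other clusters, and let $Y$ be their union together with the passive pieces assigned to the port. By \textsc{Separation}, the sets $Y$ of different ports are disjoint, and no source of one port is dissolved by another. By \textsc{Domination}, each $v\in Y$ has a path of length at most $20\Delta$ to $T$ inside $Y\cup P$. The first vertex of this path outside $Y$ lies in a source. So the sources have reach $20\Delta$, and we extend them over $Y$ by Lemma~\ref{lem:extend}. Doing this at every port of every active piece gives a partition of $V$ with the stated clusters.

Fix a $\rho$-set $B$ with $\rho\le\Delta/80$, and a vertex $v\in B$. Let $\mathcal G$ be the event that $B$ lies in one passive piece, or in one cluster of $\cQ_A$ for an active piece $A$. Condition on a forest in which $B$ lies in a piece. If that piece is a root, $\mathcal G$ has probability at least $e^{-\alpha\rho}$. Otherwise, with $x=\alpha\rho/\ln2$, it has probability at least
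\[
1-\tfrac12\min\{1,x\}\ \ge\ 2^{-x}=e^{-\alpha\rho}.
\]
By Lemma~\ref{lem:main}(ii), $p=\Pr[\mathcal G]\ge(k+2)^{-c\rho/\Delta}e^{-\alpha\rho}$.

If the piece of $v$ is passive, let $m$ be the number of sources of the port to which it is assigned. If it is active, let $m$ be the number of sources of the port with $v\in P\setminus T$, or $m=1$ if there is no such port. The choice of this port does not depend on the partitions $\cQ_A$. Its number of sources is at most the number of components of $F[T]$ plus the number of cut edges of $F[T]$. Since $\alpha\ge80/\Delta$, each $\cQ_A$ cuts an edge $e$ with probability at most $2\alpha w(e)$, whatever its weight. By Lemma~\ref{lem:main}(iii),
\[
\E[m]\le1+(k+2)^c+2\alpha k\Delta .
\]

On $\mathcal G$, the set $B$ lies either in a cluster that is not dissolved or in the set $Y$ of this port. Put $a=8\rho/\Delta\le0.1$. By Lemma~\ref{lem:extend} and Jensen's inequality, $B$ is uncut at the end with probability at least
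\[
p\cdot\E[(2m)^{-a}\mid\mathcal G]\ \ge\ p\,(2\E[m]/p)^{-a}\ \ge\ p^{1.1}\,(2\E[m])^{-8\rho/\Delta}.
\]
This gives the claimed rate.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

Let $k$ be as in Lemma~\ref{lem:frames}, and let $\beta=C\ln(k+2)$ for a sufficiently large absolute constant $C\ge10^5$. We prove the following statement for all $D>0$.
\begin{quote}
$(\ast_D)$ Every $K_r$-minor-free graph has a random partition into clusters of radius at most $D$, under which every $\rho$-set with $\rho\le D/44800$ is uncut with probability at least $e^{-\beta\rho/D}$.
\end{quote}
The theorem follows by taking $D$ to be half of the desired diameter.

Fix $G$. We prove $(\ast_D)$ for all its induced subgraphs, by induction from $0.9D$ to $D$. If $D$ is smaller than every edge weight of $G$, singleton clusters suffice. For the inductive step, denote the induced subgraph by $G$ again, and put
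\[
\Delta=D/560,\qquad \alpha_0=0.78\,\beta/D\ \ge\ 80/\Delta .
\]
We need a partition of radius $D$ and rate $\beta/D$. The partitions given by $(\ast_{0.9D})$ cut each $\rho$-set with probability at most $\beta\rho/(0.9D)\le\alpha_0\rho/\ln2$. This holds for every $\rho$, because the bound exceeds $1$ outside the range of $(\ast_{0.9D})$. We use these partitions on all non-root pieces below.

View the tree decomposition of Lemma~\ref{lem:frames} as a $k$-frame with $F$ edgeless, and sample a $\Delta$-piece forest of $G$. We first partition its root pieces, one connected component at a time. By Lemma~\ref{lem:main}(i), such a component $A$ lies in some $V_t$ and is $13\Delta$-dominated by $A\cap X_t$. If $|X_t|=1$, we make $A$ a single cluster. Otherwise we take two steps.

\paragraph*{Step 1: The Torso.}
Sample a $\Delta$-piece forest of $G[A]$ from the frame of Lemma~\ref{lem:frames}(b). Each of its root pieces either has radius at most $13\Delta\le0.9D$, or lies in a lobe and has no ports. Partition these root pieces into their connected components, which cuts no connected set. Lemma~\ref{lem:glue} gives a partition of $A$ into connected clusters, of rate
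\[
\alpha_1=1.1\alpha_0+O(\log(k+\beta))/\Delta .
\]
Every cluster that meets $X_t$ has radius at most $0.9D+21\Delta$.

\paragraph*{Step 2: The Lobes.}
A cluster that misses $X_t$ lies in a lobe. For each lobe $L$, dissolve the clusters contained in $L$ and let $Y$ be their union. As sources take the at most $k$ clusters that contain a neighbor of $L$. They meet $X_t$, and by connectivity they cover $L\setminus Y$. Following a shortest path to $A\cap X_t$ in $G[A]$ shows that they have reach $13\Delta$. Extend them over $Y$ by Lemma~\ref{lem:extend}. Now all clusters in $A$ have radius at most $0.9D+35\Delta$, and the rate is $\alpha_2=\alpha_1+8\ln(2k)/\Delta$.

\paragraph*{Conclusion.}
Every root piece of the forest of $G$ now has a partition of rate $\alpha_2$. Apply Lemma~\ref{lem:glue} to this forest with $\alpha=\alpha_2\ge\alpha_0$. The resulting clusters have radius at most $0.9D+56\Delta=D$. The rate is at most
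\[
1.21\alpha_0+\frac{O(\log(k+\beta))}{\Delta}\ \le\ \frac{0.95\,\beta+O(\log(k+\beta))}{D}\ \le\ \frac{\beta}{D}
\]
when $C$ is large enough, since the implicit constants do not depend on $C$. This proves $(\ast_D)$.

The recursive calls are made on pairwise disjoint vertex sets. The depth of the recursion is logarithmic in the ratio of $D$ to the smallest edge weight. So, after the structure of Theorem~\ref{thm:gmst} is found for each call, which succeeds with high probability, sampling takes polynomial time.\qed

\section{Piece Forests for Graphs with a Frame}\label{sec:construction}

We now prove Lemma~\ref{lem:main}. Throughout this section,
\[
\lambda=100\ln(k+2)/\Delta,\qquad N=(k+2)^{21},\qquad M=2kN .
\]
Note that $e^{\lambda\Delta/2}\ge2NM$, so \eqref{eq:conseq} is available for all $1\le K\le NM$. All random variables are drawn independently.

First draw $\theta$ uniformly from $[0,\Delta)$, and split $V$ into \emph{bands} according to the value of $\lfloor(h(v)+\theta)/\Delta\rfloor$. A $\rho$-set with $\rho\le\Delta/2$ lies in one band with probability at least $1-\rho/\Delta\ge e^{-2\rho/\Delta}$. Since $h$ is monotone on $F$-paths, the frame restricts to a $k$-frame of each band. We build the forest in each band separately. So from now on we assume that $h$ varies by at most $\Delta$. In particular, every $F$-path has length at most $\Delta$.

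The \emph{reduced length} of an edge traversed from $x$ to $y$ is $w(x,y)+h(x)-h(y)$. It lies in $[0,2w(x,y)]$, and it is zero if $y$ is a child of $x$ in $F$. The length and the reduced length of any path differ by at most $\Delta$. Call a set \emph{closed} if it contains the $F$-path of each of its vertices. Each $S_t$ is closed. So is $U_t$, because an $F$-path can leave $V_t$ only by entering $S_t$.

\subsection{The Zones}\label{sec:zones}

We process the nodes from the root down. Each node $t$ receives a \emph{level} $\ell(t)$, a \emph{domain} $\Omega_t\subseteq U_t$, a \emph{zone} $Z_t\subseteq\Omega_t$, and a \emph{stack} of ancestors. Let $(s_1,\dots,s_j)$ be the stack of the parent of $t$; at the root it is empty.
\begin{enumerate}
\item Let $\ell=\ell(t)$ be the least $i$ such that $Z_{s_i}$ contains none of the at most $k$ bases in $S_t$. If there is no such $i$, put $\ell=j+1$. The stack of $t$ is $(s_1,\dots,s_{\ell-1},t)$. We say that $t$ \emph{absorbs} $s_\ell,\dots,s_j$.
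\item Put $\Omega_t=U_t\setminus(Z_{s_1}\cup\dots\cup Z_{s_{\ell-1}})$. Let $d_t(v)$ be the least reduced length of a path in $G[\Omega_t]$ from $W_t\cap\Omega_t$ to $v$, or $\infty$ if there is no such path.
\item Draw $R_t\in[3\Delta,4\Delta]$ with $R_t-3\Delta\sim\Texp(\lambda)$, and put
\[
Z_t=\{v: d_t(v)\le R_t\}\ \cup\ \bigl((Z_{s_\ell}\cup\dots\cup Z_{s_j})\cap U_t\bigr).
\]
\end{enumerate}
A node is absorbed at most once along any path from the root.

\begin{claim}\label{clm:zones}
For every node $t$:
\begin{enumerate}
\item[(a)] The stack of $t$ has at most $k+1$ nodes. Their zones are disjoint and cover $W_t$. For each ancestor $s$ of $t$, the set $Z_s\cap U_t$ lies in one of these zones, of level at most $\ell(s)$.
\item[(b)] The sets $\Omega_t$ and $\Omega_t\setminus Z_t$ are closed. If $z$ is the base of $x\in\Omega_t$, then $d_t(z)\le d_t(x)+2\Delta$.
\item[(c)] Every $v\in Z_t$ is reached from $W_t$ by a path in $Z_t$ of reduced length at most $4\Delta$.
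\end{enumerate}
\end{claim}
\begin{proof}
We use induction on the depth of $t$. For (a), the zones of $s_1,\dots,s_{\ell-1}$ are disjoint and each contains a base in $S_t$, so $\ell\le k+1$. The zone $Z_t$ avoids them. It contains the rest of $W_t$, as well as the parts in $U_t$ of all absorbed zones.

For (b), $\Omega_t$ equals $U_t$ if $\ell=1$, and $U_t\cap(\Omega_{s_{\ell-1}}\setminus Z_{s_{\ell-1}})$ otherwise. So it is closed. The set $\{v\in\Omega_t:d_t(v)>R_t\}$ is closed, because moving to a child in $F$ has reduced length zero. Intersecting it with $\Omega_{s_j}\setminus Z_{s_j}$, when $j\ge1$, gives $\Omega_t\setminus Z_t$. The $F$-path from $x$ to $z$ lies in $\Omega_t$ and has reduced length at most $2\Delta$.

Part (c) is clear if $d_t(v)\le R_t$. Otherwise $v$ lies in an absorbed zone $Z_s$. Take the path given by induction for $s$, and use \eqref{eq:cross} to pass to a suffix that starts in $S_t$ and stays in $U_t$.
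\end{proof}

\begin{lemma}[Packing]\label{lem:packing}
Let $t^*$ be a node, $v\in U_{t^*}$, and $a\ge0$ an integer. For any choice of the radii, at most $(k+2)^{3(a+1)}$ ancestors $t$ of $t^*$ satisfy $d_t(v)\le a\Delta$.
\end{lemma}
\begin{proof}
Say that a proper ancestor $t$ of a node $s$ is \emph{close} to $s$ if $d_t(x)\le\Delta$ for some $x\in S_s$. We first show that at most $k(k+1)$ nodes are close to $s$. Label each such $t$ by the base $z\in S_s$ of such a vertex $x$. By Claim~\ref{clm:zones}(b), $z\in Z_t$. It suffices to show that nodes with the same label have different levels.

Let $t'$ be a proper descendant of $t$ with the same label $z$. By \eqref{eq:cross}, a path witnessing $d_t(x)\le\Delta$ meets $S_{t'}$ at some vertex $y$. The base of $y$ lies in $Z_t\cap S_{t'}$. So on the stack of the parent of $t'$, a single zone, of some level $i\le\ell(t)$, contains both $z$ and a base in $S_{t'}$. The latter gives $\ell(t')\ne i$. Since $z\in\Omega_{t'}$, we also have $\ell(t')\le i$. Hence $\ell(t')<\ell(t)$.

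Let $n(a)$ be the number of nodes to be counted, with $n(-1)=0$. Take one such node $t$ and a path $Q$ realizing $d_t(v)$. Define ancestors $t=t_0,t_1,\dots,t_q$ of $t^*$ so that $t_{i+1}$ absorbs $t_i$ and $t_q$ is on the stack of $t^*$. For $i\ge1$, let $x_i\in S_{t_i}$ be the last vertex of $Q$ outside $V_{t_i}$. Absorption only shortens the part of the stack excluded from the domain, so $\Omega_t\cap U_{t_i}\subseteq\Omega_{t_i}$. The suffix of $Q$ from $x_i$ therefore shows that
\[
d_{t_i}(v)\le d_t(v)-d_t(x_i).
\]
Let $i$ be the largest index such that $i=0$ or $d_t(x_i)\le\Delta$. Then $t$ equals $t_i$ or is close to $t_i$, so each $t_i$ arises from at most $(k+1)^2$ nodes $t$. Moreover, $t_i$ is either on the stack of $t^*$ or is absorbed by a node counted in $n(a-1)$. Each node absorbs at most $k+1$ others. Thus $n(a)\le(k+1)^3(1+n(a-1))$, which gives $1+n(a)\le(k+2)^{3(a+1)}$.
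\end{proof}

In the rest of this section we use Lemma~\ref{lem:packing} with $a=6$, where its bound is $N$. Together with Claim~\ref{clm:zones}(b) and (c), it gives:
\begin{equation}\label{eq:few}
\text{each $F$-path in $U_t$ meets the zones of at most $N$ ancestors of $t$.}
\end{equation}

\subsection{The Pieces}

Fix the zones. We go down the tree a second time. At each node $t$ we partition $Z_t$ into a family $\cH_t$ of parts of ports, which are permanent, and some new \emph{cells}, which are tentative.
\begin{enumerate}
\item Draw $R'_t\in[6\Delta,7\Delta]$ with $R'_t-6\Delta\sim\Texp(\lambda)$. Consider each cell $A$ created at a node absorbed by $t$. Put $T=A\cap S_t$, and let $P$ be the set of vertices within distance $R'_t$ of $T$ in $G[A\cap U_t]$. If $T\ne\emptyset$, create the port $(P,T)$ of $A$. The vertices of $(A\cap U_t)\setminus P$ are \emph{released} from $A$.
\item Let $\cH_t$ consist of the nonempty sets among these sets $P$ and the sets $H\cap U_t$, where $H\in\cH_s$ and $t$ absorbs $s$. Put $Y_t=Z_t\setminus\bigcup\cH_t$.
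\item The cells created at $t$ are those of the shifted Voronoi partition of $Y_t$ with parameter $\lambda$. Its sources are the members of $\cH_t$, and the set $X_t\cap Y_t$ if it is nonempty.
\end{enumerate}
These steps use ordinary lengths, and a cell always means the set as it was created. For a cell $A$, let $\bar A$ be the set of its vertices that are never released from it. The \emph{pieces} are the nonempty sets $\bar A$, and $\bar A$ has the ports of $A$. If the source of $A$ is $X_t\cap Y_t$, then $\bar A$ is a root. Otherwise the source is $P\cap U_t$ for a port $(P,T)$ created at an ancestor of $t$, and $\bar A$ is assigned to that port. The cell of that port was created at a proper ancestor of $t$, so this relation has no cycles.

Every vertex of $S_t\cap Z_t$ lies in an absorbed zone, by Claim~\ref{clm:zones}(a) for the parent of $t$. It therefore lies in a member of $\cH_t$. Hence $Y_t\subseteq V_t$. For $v\in Y_t$, the path of Claim~\ref{clm:zones}(c) has length at most $5\Delta$. It either meets a member of $\cH_t$, or lies in $Y_t$ and starts in $X_t$. So the sources have reach $5\Delta$, and routes have length at most $6\Delta$.

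\begin{lemma}\label{lem:valid}
The pieces form a $\Delta$-piece forest that satisfies Lemma~\ref{lem:main}(i).
\end{lemma}
\begin{proof}
A vertex $v$ enters a cell or is released only at nodes $t$ with $v\in V_t$. These nodes form a path from the root. On this path, $v$ enters a cell at the first node whose zone contains it, and such a node exists by Claim~\ref{clm:zones}(a). Afterwards it enters a new cell exactly when it is released from the previous one. So the pieces partition $V$.

Let $A$ be a cell created at $s$. Of the nodes that absorb $s$, none is an ancestor of another. So $V_t\cap U_{t'}=\emptyset$ for any two of them. It follows that the port $(P,T)$ of $A$ created at $t$ satisfies $P=\bar A\cap U_t$ and $T=\bar A\cap S_t$. This gives \textsc{Separation}. By construction, $T$ $7\Delta$-dominates $P$.

Let $A^\circ$ be the set of vertices of $A$ that lie in no $V_t$ with $t$ absorbing $s$. It contains the set $T$ of every port of $A$, and so it $7\Delta$-dominates $\bar A$. Consider the route of a vertex $v\in A^\circ$. Suppose that it contains a vertex $u\in A\cap V_t$, where $t$ absorbs $s$. The last vertex before $u$ that is outside $V_t$ lies in $A\cap S_t$. Hence $u$ is within distance $6\Delta\le R'_t$ of $A\cap S_t$ in $G[A\cap U_t]$, and $u$ is not released.

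Thus no vertex of such a route is released from $A$. Every vertex of $\bar A$ therefore reaches the source of $A$, through $\bar A$, within distance $13\Delta$. This proves \textsc{Domination} and the first part of (i). A leaf is never absorbed, so its cells have no ports.
\end{proof}

\subsection{The Analysis}

Let $B$ be a connected set. By Claim~\ref{clm:zones}(a), some ancestor of $t_B$ has a zone that meets $B$. Call $B$ \emph{unsplit} if the zone of the highest such ancestor contains $B$.

\begin{claim}\label{clm:unsplit}
A $\rho$-set $B$ with $\rho\le\Delta/4$ is unsplit with probability at least $e^{-4\lambda\rho}$.
\end{claim}
\begin{proof}
Fix $v\in B$ and reveal the radii along the path from the root to $t_B$. Suppose that no zone before $t$ has met $B$. Then $B\subseteq\Omega_t$, and $d_t(u)\le d_t(u')+2\rho$ for all $u,u'\in B$. So $Z_t$ can meet $B$ only if $d_t(v)\le6\Delta$, which happens at no more than $N$ nodes. At each such node, apply Lemma~\ref{lem:shift} to $R_t$, with the events ``$Z_t$ meets $B$'' and ``$Z_t\supseteq B$'' and $b=2\rho$. Summing gives \eqref{eq:sum} with $K=N$, and \eqref{eq:conseq} finishes the proof.
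\end{proof}

From now on the zones are fixed, and probabilities refer to the second pass. Let $\mu_t$ be $k$ plus the number of edges of $F[S_t]$ whose ends lie in different pieces. Deleting these edges from $F[S_t]$ leaves at most $\mu_t$ components, each inside one piece. So for every port $(P,T)$ created at $t$, the forest $F[T]$ has at most $\mu_t$ components.

We also have $|\cH_t|\le\mu_t$. Indeed, each member $P\cap U_t$ of $\cH_t$ meets $S_t$: this is clear for ports created at $t$, and for older ports it follows from \eqref{eq:cross}, since $T$ dominates $P$. Different members lie in different pieces, because a cell has at most one port along a path from the root. Thus there are at most $\mu_t+1$ sources at $t$.

A set may be divided among cells and released many times. The next claim shows that it pays for this only once.

\begin{claim}\label{clm:rounds}
Let $B$ be an unsplit $\rho$-set with $\rho\le\Delta$. Suppose that $\E[\mu_t]+1\le M$ for all ancestors $t$ of $t_B$. Then the probability $p$ that $B$ lies in one piece satisfies \eqref{eq:sum} with $K=NM$ and $b=3\rho$.
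\end{claim}
\begin{proof}
Let $t_1,\dots,t_q$ be the ancestors of $t_B$ whose zones meet $B$, from the top down. Since $B$ is unsplit, all these zones contain $B$, and $t_{j+1}$ absorbs $t_j$. By Lemma~\ref{lem:packing}, $q\le N$. Say that \emph{round $j$ is reached} if $B\subseteq Y_{t_j}$. Round $1$ is always reached.

Condition on the choices made along this path before the shifts at $t_j$ are drawn, and suppose that round $j$ is reached. For a source $\Sigma$ at $t_j$, let $A_\Sigma$ be its cell. If $j<q$, let $P_\Sigma$ be the set $P$ formed from $A_\Sigma$ at $t_{j+1}$. If $j=q$, put $P_\Sigma=A_\Sigma$. Consider the events
\[
\mathcal E_\Sigma=\{P_\Sigma\cap B\ne\emptyset\},\qquad
\mathcal E'_\Sigma=\mathcal E_\Sigma\cap\{B\subseteq A_\Sigma\},\qquad
\mathcal E''_\Sigma=\{B\subseteq P_\Sigma\}.
\]
Raising the shift of $\Sigma$ enlarges $A_\Sigma$, and hence also $P_\Sigma$. By (V2), Lemma~\ref{lem:shift} applies to this shift and the events $\mathcal E_\Sigma,\mathcal E'_\Sigma$ with $b=2\rho$. If $j<q$, it also applies to $R'_{t_{j+1}}$ and the events $\mathcal E'_\Sigma,\mathcal E''_\Sigma$ with $b=\rho$, because $B\subseteq U_{t_{j+1}}$. If $j=q$, these last two events coincide. In both cases,
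\begin{equation}\label{eq:round}
\Pr[\mathcal E_\Sigma]+\eta\le e^{3\lambda\rho}\bigl(\Pr[\mathcal E''_\Sigma]+\eta\bigr).
\end{equation}

If no $\mathcal E_\Sigma$ occurs, then $j<q$, all of $B$ is released at $t_{j+1}$, and round $j+1$ is reached. So some $\mathcal E_\Sigma$ occurs in some reached round. The events $\mathcal E''_\Sigma$ of all reached rounds are disjoint, since vertices of ports never enter new cells.

Each $\mathcal E''_\Sigma$ implies that $B$ lies in one piece. For $j<q$ this holds because a port lies in its piece. For $j=q$, let $t$ be any node that absorbs $t_q$. It is not an ancestor of $t_B$, so $B\not\subseteq V_t$. Every vertex of $B\cap V_t$ is then within distance $\rho\le R'_t$ of $B\cap S_t$ in $G[B\cap U_t]$, and is not released.

Now sum \eqref{eq:round} over the sources of all reached rounds and take expectations. The expected number of terms is at most $NM$, which gives \eqref{eq:sum}.
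\end{proof}

The hypothesis of Claim~\ref{clm:rounds} is trivial when $F$ has no edges, since then $\mu_t=k$. In general we obtain it by applying the claim to the edges of $F$.

\begin{claim}\label{clm:mu}
For every node $t$, we have $\E[\mu_t]+1\le M$.
\end{claim}
\begin{proof}
We use induction on the depth of $t$. For each edge $e$ of $F[S_t]$, the node $t_e$ is a proper ancestor of $t$. If $e$ is unsplit, then by Claim~\ref{clm:rounds} and \eqref{eq:conseq} its ends lie in different pieces with probability at most $6\lambda w(e)$. The total weight of $F[S_t]$ is at most $k\Delta$.

If $e$ is not unsplit, then for some ancestor $s$ of $t$, one end of $e$ is in $Z_s$ and the other is in $\Omega_s\setminus Z_s$. As $\Omega_s\setminus Z_s$ is closed, each $s$ accounts for at most one edge of each $F$-path. By \eqref{eq:few}, there are at most $kN$ such edges. Altogether, $\E[\mu_t]+1\le1+k+6\lambda k\Delta+kN\le M$.
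\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:main}]
The construction takes polynomial time, and Lemma~\ref{lem:valid} gives (i). For (ii), combine the choice of bands with Claims~\ref{clm:unsplit}, \ref{clm:rounds} and~\ref{clm:mu} and with \eqref{eq:conseq}. A $\rho$-set with $\rho\le\Delta/6$ lies in one piece with probability at least $e^{-2\rho/\Delta}\,e^{-4\lambda\rho}\,e^{-6\lambda\rho}$.

For (iii), the weight bound holds because $T\subseteq S_t$. Fix the bands and the zones. By Lemma~\ref{lem:packing}, at most $N$ nodes $s$ satisfy $v\in Z_s\cap V_s$. A port with $v\in P\setminus T$ was created at one of them. The cell that gives the piece of $v$ was also created at one of them, say $s$. If this piece is assigned to a port, that port was created at an ancestor of $s$ whose zone meets $S_s$. By \eqref{eq:few}, there are at most $kN$ such ancestors for each $s$. So $\kappa(v)$ is at most the sum of $\mu_t$ over a list of at most $N+kN^2$ nodes, determined by the zones alone. By Claim~\ref{clm:mu}, $\E[\kappa(v)]\le(N+kN^2)M$.
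\end{proof}

\section{Applications}\label{sec:apps}

\subsection{Strong Sparse Covers: Proof of Theorem~\ref{thm:cover}}

Covers need only the zones and the packing lemma.

\begin{lemma}\label{lem:cover}
Let $G$ have a $k$-frame, and let $\Delta>0$. There is a family of vertex sets such that every $(\Delta/3)$-set lies in a member, and every vertex lies in at most $\poly(k)$ members. Each member $C$ either has radius at most $6\Delta$, or lies in some $V_t$ and is $6\Delta$-dominated by $C\cap X_t$.
\end{lemma}
\begin{proof}
Form the bands for $\theta=0$ and for $\theta=\Delta/2$. Every $(\Delta/3)$-set lies in one of these bands, and every vertex lies in two. So it suffices to treat one band. Build its zones with arbitrary radii in $[3\Delta,4\Delta]$, and put $I_t=\Omega_t\cap V_t$. Let $C_t$ be the ball of radius $6\Delta$ around $X_t\cap I_t$ in $G[I_t]$. For each $u\in S_t\cap\Omega_t$, let $C_{u,t}$ be the ball of radius $6\Delta$ around $u$ in $G[I_t\cup\{u\}]$.

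Suppose first that $F$ has no edges. Take the sets $C_t$ and the sets $C_u=\bigcup_tC_{u,t}$. If $v\in C_t$, or $v\in C_{u,t}\setminus\{u\}$, then $v\in V_t$ and $d_t(v)\le7\Delta$. By Lemma~\ref{lem:packing} and $|S_t|\le k$, the vertex $v$ lies in $\poly(k)$ members.

Let $B$ be a $(\Delta/3)$-set, and let $t$ be the highest ancestor of $t_B$ whose zone meets $B$. Then $B\subseteq I_t$, and $\Omega_t$ contains a path from $W_t$ to $B$ of reduced length at most $4\Delta$. Take its suffix $Q$ from its last vertex $u$ in $W_t$. The rest of $Q$ lies in $I_t$, and $Q$ has length at most $5\Delta$. So $B\subseteq C_t$ if $u\in X_t$, and $B\subseteq C_{u,t}$ if $u\in S_t$.

For general $F$, the set $S_t$ may be large, so we group the sets by base instead. For a base $z\in S_t\cap\Omega_t$, let $C'_{z,t}$ be the union of all paths of length at most $6\Delta$ that start at $z$, descend along $F$ inside $S_t\cap\Omega_t$, and then stay in $I_t$. Take the sets $C_t$ and the sets $C'_z=\bigcup_tC'_{z,t}$, which have radius at most $6\Delta$. If $v\in C'_{z,t}$, then either $z$ is the base of $v$, or $v\in V_t$ and $d_t(v)\le7\Delta$. As $S_t$ contains at most $k$ bases, $v$ again lies in $\poly(k)$ members.

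Finally, suppose that the path $Q$ above starts at $u\in S_t$, and let $z$ be the base of $u$. Prepend the path in $F$ from $z$ to $u$, which lies in $S_t\cap\Omega_t$. This adds no reduced length, so the length is still at most $5\Delta$. Hence $B\subseteq C'_{z,t}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cover}]
Apply Lemma~\ref{lem:cover} to the tree decomposition of Lemma~\ref{lem:frames}, and keep the members of radius at most $6\Delta$. Let $A$ be a connected component of any other member. Then $A\subseteq V_t$ for a node with $|X_t|>1$, and $A\cap X_t$ $6\Delta$-dominates $A$. Cover $G[A]$ by Lemma~\ref{lem:cover}, using the frame of Lemma~\ref{lem:frames}(b). Each resulting set has radius at most $6\Delta$ or lies in a lobe.

Drop the sets that lie in a lobe. In their place, for each $u\in A\cap X_t$, add one set: the union, over all lobes $L$ adjacent to $u$, of the ball of radius $7\Delta$ around $u$ in $G[L\cup\{u\}]$. By domination, every $(\Delta/3)$-set inside a lobe lies in an added set. By Lemma~\ref{lem:frames}(a), each vertex lies in at most $k$ added sets.

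All clusters now have strong diameter at most $14\Delta$. Every ball of radius $\Delta/6$ lies in one of them, and every vertex lies in $\poly(k)=\poly(r)$ of them.
\end{proof}

\subsection{Partition Covers and Spanning Tree Covers}

\begin{corollary}\label{cor:partition}
Let $G$ be an $n$-vertex $K_r$-minor-free graph, $q\ge1$ and $\Delta>0$. There are $O(r^{1/q}\log n)$ partitions of $G$ into clusters of strong diameter $O(q\Delta)$ such that every ball of radius $\Delta$ lies in a cluster of one of them.
\end{corollary}
\begin{proof}
Apply Theorem~\ref{thm:main} with diameter $Cq\Delta$, for a large constant $C$. Each ball of radius $\Delta$ is uncut with probability at least $r^{-1/q}$. Take independent samples and use a union bound.
\end{proof}

A \emph{spanning tree cover} with stretch $\sigma$ is a family of spanning trees of a connected graph such that every distance is preserved up to a factor $\sigma$ in one of the trees. Elkin and Shabat~\cite[Theorem~3]{ES26} give the following reduction. Suppose that, for every $\Delta$, every minor of an $n$-vertex graph $G$ has $s$ partitions into clusters of strong radius at most $a\Delta$, such that any two vertices at distance at most $\Delta$ share a cluster in one of them. Then $G$ has a spanning tree cover with stretch $O(a)$ and $O(s\log n)$ trees. Combining this with Corollary~\ref{cor:partition} gives:

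\begin{corollary}
For every $q\ge1$, every connected $n$-vertex $K_r$-minor-free graph has a spanning tree cover with stretch $O(q)$ and $O(r^{1/q}\log^2n)$ trees.
\end{corollary}

For stretch $O(q)$, the spanning tree covers of~\cite{ES26} have $O(q\,r^{2+1/q}\log^2n)$ trees.

\end{document}
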